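% Claude. Autonomous unpublished manuscript
\input amstex
\documentstyle{amsppt}
\magnification=1200
\nologo
\NoRunningHeads
\define\A{\Bbb A}
\define\Spec{\operatorname{Spec}}

\topmatter
\title Mapping cylinders and uniform rationality \endtitle

\abstract
Gromov asked whether every smooth rational variety is uniformly rational,
that is, covered by open subsets of affine space.  We settle the stable
form of this question.  If $X$ is a smooth variety over an infinite field,
$m\geq 2$, and $X\times\A^m$ is rational, then $X\times\A^m$ is uniformly
rational.  Thus the product of a smooth rational variety with a plane is
uniformly rational, and every smooth stably rational variety is stably
uniformly rational.  The proof resembles a mapping cylinder argument from
Oka theory.  We deduce that the answer to
Gromov's question is affirmative for vector bundles and projective bundles
of fibre dimension at least two over an arbitrary smooth base.
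\endabstract
\endtopmatter

\document

\subhead Introduction \endsubhead
A variety is {\it uniformly rational\/} if each of its points has a
neighbourhood isomorphic to an open subset of affine space.  Such a variety
is smooth and rational, and Gromov asked whether the converse holds
\cite{G, 3.5.E$'''$}.  It holds for complex curves and surfaces, and uniform
rationality survives blowing up a smooth centre \cite{G, BHSV, BB}, but the
question is open in every dimension from three on.  To our knowledge, its
stable form has also been open: does a smooth rational or stably rational
variety become uniformly rational when multiplied by an affine space of
large enough dimension?  The closest earlier result is Banecki's theorem
that a smooth retract rational variety is locally a {\it retract\/} of an
open subset of affine space \cite{B}.  We answer the stable question
affirmatively and show that for a rational variety of any dimension, a plane
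is enough.  More precisely, if $X$ is smooth and $m\geq 2$, then
$X\times\A^m$ is uniformly rational as soon as it is rational (Theorem~3).
We do not settle the cases $m=1$ and $m=0$; the latter is Gromov's original
question.

The method resembles L\'arusson's proof that interpolation implies
approximation in Oka theory \cite{L}.  There, a map $R\to S$ is factored as
a closed embedding $R\to S\times\Bbb C^r$ followed by a projection.  The
problem at hand is solved in this mapping cylinder, and the embedded copy
of $R$ is then traded for a section of the projection that approximates it.
We treat an \'etale map $X\to\A^n$ in the same way, with approximation along
a hypersurface in place of uniform approximation on a compact set.  The
benefit is that a section, unlike $X$, can be straightened by a Cremona
transformation.  We first set up the factorization, then move $X$ into the
cylinder, and then straighten.  The paper ends with applications to bundles
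and with remarks on the cases that remain.

\subhead Factorization by a general projection \endsubhead
We work over an infinite field $k$ with algebraic closure $\bar k$.  A
variety is an integral separated scheme of finite type over $k$.  The letter
$\Sigma$ always denotes a nonempty finite set of closed points, and
$\Cal O_{X,\Sigma}$ is the semilocal ring of $X$ at $\Sigma$.  A rational map
$X\dashrightarrow\A^N$ is an {\it embedding at $\Sigma$\/} if it identifies
a neighbourhood of $\Sigma$ with a locally closed subvariety of $\A^N$.

A variety $W$ is uniformly rational {\it along\/} a subset $C$ if $C$ has a
neighbourhood isomorphic to an open subset of affine space.  To verify this,
it suffices to find a birational map $W\dashrightarrow\A^N$ that is regular
and \'etale at every point of $C$.  Indeed, the set where the map is regular
and \'etale is open, and on that set the map is an open immersion by
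Zariski's Main Theorem.

Let $Y$ be a closed subscheme of $\A^r$ containing $\Sigma$.  Call a linear
surjection $p:\A^r\to\A^s$ {\it good\/} for $Y$ if, for every point
$x\in Y(\bar k)$ over $\Sigma$,
\roster
\item"{(a)}" $\Bbb P(\ker p)$ is disjoint from the closure in
$\Bbb P^{r-1}$ of the set of directions of the vectors $y-x$, where
$y\in Y(\bar k)$ and $y\neq x$, and
\item"{(b)}" $\ker p\cap T_xY=0$.
\endroster
The closure in (a) has dimension at most $\dim Y$, so a general $p$ satisfies
(a) if $\dim Y<s$.  A general $p$ satisfies (b) if $\dim T_xY\leq s$.  As $k$
is infinite, a general $p$ can be chosen over $k$.  The following lemma is
standard.  It is the elementary part of the presentation lemmas of Quillen
and Gabber (see \cite{CHK}).

\proclaim{Projection Lemma}  If $p$ is good for $Y$, then $p|Y$ is finite,
$Y\cap p^{-1}(p(\Sigma))=\Sigma$, and $p|Y$ is a closed immersion over a
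neighbourhood of $p(\Sigma)$.  In particular, the map
$\Cal O_{\A^s,p(\Sigma)}\to\Cal O_{Y,\Sigma}$ is surjective.
\endproclaim

\demo{Proof}  The assertions may be checked over $\bar k$.  The closure in
(a) contains the points of $Y$ at infinity, so $p|Y$ is finite.  By (a), the
fibre of $p|Y$ through a point $x$ over $\Sigma$ is supported at $x$, and by
(b), it is reduced.  By Nakayama's Lemma, $\Cal O_{\A^s}\to p_*\Cal O_Y$ is
surjective near $p(x)$.
\qed\enddemo

We use the lemma twice.  First, let $X$ be a smooth affine variety of
dimension $n$ and let $N>n$.  Embedding $X$ in $\A^r$ with $r\geq N$ and
projecting, we obtain a morphism $X\to\A^N$ that is an embedding at $\Sigma$.

Second, let $X$ be a closed subvariety of $\A^{n+m}$ of dimension $n\geq 1$,
smooth along $\Sigma$, and let $f$ be a nonzero regular function on $X$ that
vanishes on $\Sigma$.  The zero set of $f$ has dimension less than $n$.
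Choose $p:\A^{n+m}\to\A^n$ satisfying (a) for this zero set, such that
$\ker p\cap T_xX=0$ for all $x$ over $\Sigma$.  Then $\pi=p|X$ is \'etale at
$\Sigma$, and $p$ is good for each of the subschemes $f^j=0$, $j\geq 1$, of
$X$.  After a linear change of coordinates, $p$ is the projection onto the
first $n$ coordinates, and $\pi$ is factored as
$$X @>(\pi,b)>> \A^n\times\A^m @>p>> \A^n,$$
where the first map is the inclusion.  Following \cite{L}, we call
$\A^n\times\A^m$ a {\it mapping cylinder\/} for $\pi$.  Write
$R=\Cal O_{X,\Sigma}$ and $B=\Cal O_{\A^n,\pi(\Sigma)}$.  By the lemma,
$$B\to R/f^jR,\quad g\mapsto g\circ\pi,\quad\text{is surjective for all }
j\geq 1. \tag 1$$
This is our substitute for the Runge theorem.  Applied to the components of
$b$, it says that $X$ is approximated, to any order along $f=0$, by sections
$(\operatorname{id},h)$ of $p$ with $h\in B^m$.

\subhead Moving a subvariety of codimension at least two \endsubhead
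Two birational embeddings of a variety in codimension at least two differ by
a Cremona transformation.  This goes back to Jelonek \cite{Je} and to Mella
and Polastri \cite{MP}.  We need the transformation to be an isomorphism at
the generic point of the subvariety, and we need it over $k$, so we give the
short argument, which exchanges one coordinate at a time.

Let $K$ be the function field of a smooth variety of dimension $n$, so
$\dim\Omega_{K/k}=n$, and let $N\geq n+2$.  Call $a\in K^N$ {\it
generating\/} if $k(a_1,\dots,a_N)=K$, and view $a$ as a $K$-point of $\A^N$.
Say that two generating tuples are {\it equivalent\/} if one is taken to the
other by a birational self-map of $\A^N$ that is an isomorphism near it.
Linear changes of coordinates over $k$ are equivalences.

Here is a second kind of equivalence.  Suppose that $a_i$ is {\it
superfluous}, meaning that the other entries of $a$ generate $K$.  Then $a_i$
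may be replaced by any $c\in K$.  Namely, $c-a_i$ is the value at $a$ of a
quotient $g_1/g_2$ of polynomials in the variables other than $t_i$, with
$g_2(a)\neq 0$, and $t_i\mapsto t_i+g_1/g_2$ defines an automorphism of the
open set $g_2\neq 0$.

To produce superfluous entries, suppose that $K=L(u_1,\dots,u_r)$ for an
intermediate field $L$ and that $d=\dim\Omega_{K/L}<r$.  After renumbering,
$du_1,\dots,du_d$ is a basis of $\Omega_{K/L}$.  Then $K$ is finite and
separable over $L(u_1,\dots,u_d)$.  Since $k$ is infinite, some $k$-linear
combination of $u_{d+1},\dots,u_r$ with a nonzero coefficient is a primitive
element.  Hence, after a $k$-linear change of $u_1,\dots,u_r$,
$$du_1,\dots,du_d\text{ is a basis of }\Omega_{K/L}
\quad\text{and}\quad K=L(u_1,\dots,u_{d+1}). \tag 2$$

Now let $a$ and $a'$ be generating.  By (2) with $L=k$, we may assume that
$da'_1,\dots,da'_n$ is a basis of $\Omega_{K/k}$ and that
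$K=k(a'_1,\dots,a'_{n+1})$.  Let $0\leq j\leq n$ and suppose that $a$ is
equivalent to a generating tuple
$$(a'_1,\dots,a'_j,u_1,\dots,u_{N-j}),$$
as it is for $j=0$.  For $L=k(a'_1,\dots,a'_j)$ we have
$\dim\Omega_{K/L}=n-j$.  Since $N-j\geq n-j+2$, a linear change as in (2)
makes $u_{N-j}$ superfluous.  We replace it by $a'_{j+1}$ and permute the
entries.  After $n+1$ such steps, the tuple begins with
$a'_1,\dots,a'_{n+1}$.  Each remaining entry is then superfluous and can be
replaced by the corresponding entry of $a'$.  This establishes the form of
the result that we need.

\proclaim{Theorem 1}  Let $K$ be the function field of a smooth variety of
dimension $n$.  If $N\geq n+2$, then any two generating tuples in $K^N$ are
equivalent.
\endproclaim

\subhead Straightening in the mapping cylinder \endsubhead
Let $X$ be a smooth variety of dimension $n\geq 1$ with function field $K$,
let $m\geq 1$, and set $N=n+m$.  Suppose that we are given a birational map
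$$\Psi:X\times\A^m\dashrightarrow\A^N$$
that is an isomorphism near the generic point of the zero section
$X\times\{0\}$, such that the rational map $\Psi(\cdot,0)$ is an embedding at
$\Sigma$.  The map $\Psi$ itself may be undefined at the points of
$\Sigma\times\{0\}$.  We will modify it so that it becomes regular and
\'etale along $\Sigma\times\A^m$.

Only a neighbourhood of $\Sigma$ matters, so we replace $X$ by the closure of
the image of $\Psi(\cdot,0)$.  Thus $X$ is a closed subvariety of $\A^N$,
smooth along $\Sigma$, and $\Psi(\cdot,0)$ is the inclusion.  Let
$R=\Cal O_{X,\Sigma}$ and let $y=(y_1,\dots,y_m)$ be the coordinates on
$\A^m$.  The components of $\Psi$ are quotients of polynomials in $K[y]$,
with a common denominator whose constant term is $1$.  Choose a nonzero
regular function $f$ on $X$, vanishing on $\Sigma$, such that the
coefficients of these polynomials lie in $R[1/f]$ and $\Psi$ is \'etale
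along the zero section over $\Spec R[1/f]$.

Having chosen $f$, we choose the mapping cylinder, so that
$\Psi(\cdot,0)=(\pi,b)$ and (1) holds.  This requires only a linear change of
coordinates on $\A^N$, which does not affect the conditions on $f$.  Now
write
$$\Psi=(\pi,\,b)+(\Lambda_1y,\,\Lambda_2y)+P/Q. \tag 3$$
Here $\Lambda_1$ and $\Lambda_2$ are matrices over $R[1/f]$ of sizes
$n\times m$ and $m\times m$, the vector $P\in R[1/f][y]^N$ has no terms of
degree less than $2$, and $Q\in R[1/f][y]$ has constant term $1$.

Since $\pi$ is \'etale at $\Sigma$, the derivations $\partial/\partial\pi_i$
preserve $R$.  Let $\partial b$ be the Jacobian matrix of $b$ with respect to
them; its entries lie in $R$.  Along the zero section, the Jacobian matrix of
$\Psi$ with respect to $(\pi,y)$ is
$$\pmatrix I&\Lambda_1\\ \partial b&\Lambda_2\endpmatrix.$$
It is invertible over $R[1/f]$, and therefore so is
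$T=\Lambda_2-\partial b\,\Lambda_1$.  Precomposing $\Psi$ with the birational
map $(x,y)\mapsto(x,T(x)^{-1}y)$ preserves the form (3) and arranges that
$$\Lambda_2-\partial b\,\Lambda_1=I. \tag 4$$

Next we shrink the fibres.  Multiplying the fibre coordinate by a high power
of a function is the device that Gromov used to extend algebraic sprays
\cite{G, 3.5.B}.  Take $c\geq 1$ such that $f^c\Lambda_1$, $f^c\Lambda_2$,
$f^cP$, and $f^cQ$ have coefficients in $R$.  Let $e=2c+2$ and define
$$(w,z)=\Psi(x,f^ey),$$
where $w$ has $n$ components and $z$ has $m$.  This is again a birational map
to $\A^N$.

Let $S$ be the localization of $R[y]$ at the multiplicative set $1+fR[y]$.
The elements of $S$ are regular along $\Sigma\times\A^m$, and $f$ lies in the
Jacobson radical of $S$.  Congruences between vectors are meant
componentwise.  We have $Q(f^ey)\in 1+fR[y]$ and
$P(f^ey)\in f^{2e-c}R[y]^N$, and $2e-c\geq e+2$.  Writing $\delta=w-\pi$, we
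obtain from (3) that
$$\delta\equiv f^e\Lambda_1y,\qquad z\equiv b+f^e\Lambda_2y
\pmod{f^{e+2}S}. \tag 5$$
In particular, the components of $\delta$ lie in $f^{c+2}S$, so the product of
any two of them lies in $f^{2c+4}S=f^{e+2}S$.

Let $g\in B=\Cal O_{\A^n,\pi(\Sigma)}$.  It has a denominator whose value at
$\pi$ is a unit in $R$.  The value of this denominator at $w$ is the same
modulo $fS$, so it is a unit in $S$.  Thus $g(w)\in S$, and by Taylor's
formula,
$$g(w)\equiv g(\pi)+Dg(\pi)\,\delta \pmod{f^{e+2}S}, \tag 6$$
where $Dg$ is the row of partial derivatives of $g$.  Note that the modulus
in (6) is the same for all $g$.

We now trade $X$ for a section of the mapping cylinder.  By (1), there are
$h\in B^m$ and $F\in B$ with
$$h(\pi)\equiv b\pmod{f^{e+2}R},\qquad F(\pi)\equiv f\pmod{f^3R}.$$
Differentiating the first congruence gives $Dh(\pi)\equiv\partial b$ modulo
$f^{e+1}R$.  By (6) and (5),
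$$h(w)\equiv b+\partial b\,\delta\equiv b+f^e\,\partial b\,\Lambda_1y
\pmod{f^{e+2}S}.$$
Subtracting this from the formula for $z$ in (5) and using (4), we get
$$z-h(w)\equiv f^ey\pmod{f^{e+2}S}. \tag 7$$
Since $c+2\geq 3$, (6) also shows that $F(w)\equiv f$ modulo $f^3S$.  Hence
$F(w)=fu$, where $u\in 1+f^2S$ is a unit, and in particular $F\neq 0$.

Finally, we postcompose with the Cremona transformation
$$(w,z)\mapsto(w,z'),\qquad z'=\frac{z-h(w)}{F(w)^e},$$
which straightens the section $(\operatorname{id},h)$ and expands the fibres
of the cylinder.  By (7), the components of $z'$ lie in $S$, and
$$(w,z')\equiv(\pi,y)\pmod{f^2S}.$$
Thus the birational map $(w,z'):X\times\A^m\dashrightarrow\A^N$ is regular
along $\Sigma\times\A^m$.  As $f$ vanishes on $\Sigma$, the map has the same
differential there as the \'etale map $(\pi,y)$.  It is therefore an open
immersion near $\Sigma\times\A^m$, and we have the following criterion.

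\proclaim{Theorem 2}  Let $X$ be a smooth variety of dimension $n\geq 1$, let
$\Sigma$ be a finite set of closed points of $X$, and let $m\geq 1$.  Suppose
that there is a birational map $X\times\A^m\dashrightarrow\A^{n+m}$ that is an
isomorphism near the generic point of the zero section and whose restriction
to the zero section is an embedding at $\Sigma$.  Then $X\times\A^m$ is
uniformly rational along $\Sigma\times\A^m$.
\endproclaim

\subhead Rationality implies uniform rationality for products with a plane
\endsubhead
When $m\geq 2$, Theorem 1 supplies the hypothesis of Theorem 2.  This gives
our main result.

\proclaim{Theorem 3}  Let $X$ be a smooth variety over an infinite field and
let $m\geq 2$.  If $X\times\A^m$ is rational, then it is uniformly rational.
Moreover, it is uniformly rational along $\Sigma\times\A^m$ for every finite
set $\Sigma$ of closed points contained in an affine open subset of $X$.
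\endproclaim

\demo{Proof}  It suffices to prove the second assertion, since every closed
point of $X\times\A^m$ lies over a closed point of $X$.  We may assume that
$X$ is affine.  If $n=\dim X=0$, then rationality forces $X=\Spec k$, so let
$n\geq 1$.  Let $K$ be the function field of $X$ and set $N=n+m$.

Take a birational map $\Psi_0:X\times\A^m\dashrightarrow\A^N$.  It is an
isomorphism on a dense open set.  As $k$ is infinite, this set meets
$X\times\{y_0\}$ for some $y_0\in k^m$, and after a translation, $y_0=0$.
Then $a=\Psi_0(\cdot,0)\in K^N$ is a generating tuple.

By the Projection Lemma, there is a morphism $a':X\to\A^N$ that is an
embedding at $\Sigma$, and $a'$ is a generating tuple as well.  Since
$N\geq n+2$, Theorem 1 gives a birational self-map $\gamma$ of $\A^N$ that is
an isomorphism near $a$ and takes $a$ to $a'$.  The map $\gamma\circ\Psi_0$ is
an isomorphism near the generic point of the zero section and restricts to
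$a'$ on it, so Theorem 2 applies.
\qed\enddemo

Hence $X\times\A^2$ is uniformly rational for every smooth rational variety
$X$.  Also, a smooth variety is stably rational if and only if its product
with some affine space is uniformly rational.  The latter property is
therefore a stable birational invariant of smooth varieties.

\subhead An application to bundles \endsubhead
Uniform rationality is a local property, so Theorem 3 answers Gromov's
question, as he posed it, for every variety that is locally a product with a
plane.

\proclaim{Theorem 4}  Let $W\to X$ be a Zariski-locally trivial fibre bundle
over a smooth variety, with a uniformly rational fibre of dimension
$m\geq 2$.  If $W$ is rational, then $W$ is uniformly rational.
\endproclaim

\demo{Proof}  Every point of $W$ has a neighbourhood isomorphic to an open
subset of $X\times\A^m$.  Hence $X\times\A^m$ is rational, and Theorem 3
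applies.
\qed\enddemo

This covers affine bundles, vector bundles, and their projectivizations,
whenever the fibre has dimension at least two.  For example, the tangent
bundle of a smooth rational variety is uniformly rational (the case of curves
being clear).  The base in Theorem 4 need not be rational.  If $X$ is a smooth
model of one of the irrational complex threefolds of \cite{BCSS}, for which
$X\times\Bbb P^3$ is rational, then $X\times\Bbb P^3$ is uniformly rational.

Jouanolou showed that every quasi-projective variety carries an affine bundle,
Zariski-locally trivial, with an affine total space \cite{Jo}.  In \cite{L},
the ellipticity of such a total space is used to characterize an Oka property
of the base.  Stable rationality has a parallel description.

\proclaim{Theorem 5}  A smooth quasi-projective variety is stably rational if
and only if it is the base of an affine bundle whose total space is affine and
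uniformly rational.
\endproclaim

\demo{Proof}  If there is such a bundle over $X$, then $X$ is stably rational
by local triviality.  Conversely, let $J\to X$ be Jouanolou's bundle.  If $X$
is stably rational, then so is $J$.  Choose $m\geq 2$ such that $J\times\A^m$
is rational.  It is affine, it is an affine bundle over $X$, and it is
uniformly rational by Theorem 3.
\qed\enddemo

\subhead Remarks \endsubhead
For stably rational varieties, Theorem 3 strengthens Banecki's theorem
\cite{B}.  His local retraction from an open subset of affine space can be
taken to be the projection of a product.  Our proof does not use his result,
but the plan of repairing a rational map along its bad hypersurface with the
help of a general projection is in the spirit of his.  Complete uniformly
rational complex varieties are algebraically elliptic \cite{AKZ}, and
ellipticity passes from $X\times\Bbb P^m$ to $X$.  So we also recover the
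ellipticity of smooth projective stably rational complex varieties.  For
recent work on how rationality relates to ellipticity, see \cite{KM}.

The finite set $\Sigma$ in Theorem 3 cannot be replaced by an arbitrary affine
subvariety.  If $X$ is affine and $U$ is a neighbourhood of the whole zero
section in $X\times\A^m$, then $\operatorname{Pic}X$ injects into
$\operatorname{Pic}U$.  Thus $U$ is not an open subset of affine space unless
$\operatorname{Pic}X=0$.

The hypothesis $m\geq 2$ was used only in Theorem 1, and that theorem fails
in codimension one: a rational plane sextic with ten nodes is not Cremona
equivalent to a line.  Theorem 2 holds for $m=1$, and its converse is
immediate.  The case $m=1$ is thereby reduced to the question of whether $X$
can be embedded, near a given point, as a hypersurface in the one Cremona
equivalence class, or one of the classes, in which the zero section of
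$X\times\A^1$ lies under a birational map to $\A^{n+1}$.  We do not know
whether this is always possible.

Finally, let $x$ be a $k$-point of a smooth rational variety $X$ of dimension
$n$.  By Theorem 3, the local ring of $X\times\A^2$ at $(x,0)$ is isomorphic
to that of $\A^{n+2}$ at the origin.  Over an algebraically closed field,
Gromov's question has thus become a cancellation problem for local rings: can
the two extra variables be removed?

\Refs
\widestnumber\key{BHSV}

\ref\key AKZ \by I. Arzhantsev, S. Kaliman, and M. Zaidenberg
\paper Varieties covered by affine spaces, uniformly rational varieties and
their cones \jour Adv. Math. \vol 437 \yr 2024 \pages 109449 \endref

\ref\key B \by J. Banecki
\paper Retract rational varieties are uniformly retract rational
\paperinfo arXiv:2411.17892 \endref

\ref\key BCSS \by A. Beauville, J.-L. Colliot-Th\'el\`ene, J.-J. Sansuc, and
P. Swinnerton-Dyer \paper Vari\'et\'es stablement rationnelles non
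rationnelles \jour Ann. of Math. (2) \vol 121 \yr 1985 \pages 283--318 \endref

\ref\key BHSV \by G. Bodn\'ar, H. Hauser, J. Schicho, and O. Villamayor
\paper Plain varieties \jour Bull. Lond. Math. Soc. \vol 40 \yr 2008
\pages 965--971 \endref

\ref\key BB \by F. Bogomolov and C. B\"ohning
\paper On uniformly rational varieties
\jour Amer. Math. Soc. Transl. Ser. 2 \vol 234 \yr 2014 \pages 33--48 \endref

\ref\key CHK \by J.-L. Colliot-Th\'el\`ene, R. T. Hoobler, and B. Kahn
\paper The Bloch--Ogus--Gabber theorem \jour Fields Inst. Commun. \vol 16
\yr 1997 \pages 31--94 \endref

\ref\key G \by M. Gromov
\paper Oka's principle for holomorphic sections of elliptic bundles
\jour J. Amer. Math. Soc. \vol 2 \yr 1989 \pages 851--897 \endref

\ref\key Je \by Z. Jelonek
\paper The extension of regular and rational embeddings
\jour Math. Ann. \vol 277 \yr 1987 \pages 113--120 \endref

\ref\key Jo \by J.-P. Jouanolou
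\paper Une suite exacte de Mayer--Vietoris en $K$-th\'eorie alg\'ebrique
\jour Lecture Notes in Math. \vol 341 \yr 1973 \pages 293--316 \endref

\ref\key KM \by Y. Kusakabe and T. Miyazaki
\paper Meromorphic approximation of holomorphic maps into algebraically
elliptic projective varieties \paperinfo arXiv:2610.32384 \endref

\ref\key L \by F. L\'arusson \paper Mapping cylinders and the Oka principle
\jour Indiana Univ. Math. J. \vol 54 \yr 2005 \pages 1145--1159 \endref

\ref\key MP \by M. Mella and E. Polastri
\paper Equivalent birational embeddings \jour Bull. Lond. Math. Soc.
\vol 41 \yr 2009 \pages 89--93 \endref

\endRefs

\enddocument
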